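\documentclass[a4paper, 11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\step}[2]{\vspace*{1ex}\noindent\underline{#1 step.}\hspace*{1ex}#2\par}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemme}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Energy cascades and standing waves for the conformal flow on $\mathbb{S}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\refname}{Bibliography}
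\maketitle

\begin{abstract}
We prove that the conformal flow, which is the resonant system of the cubic wave equation on $\Sp$, is weakly turbulent. A ground state located at frequency $N$ and perturbed by a relative amount $1/N$ can send almost all of its energy to frequencies above $cN^3$. As a consequence, small data can become arbitrarily large in $H^s$ for every $s>\frac12$ other than the energy exponent, both for the conformal flow and for the defocusing cubic wave equation on $\Sp$. On $\R\times\Sp$ we obtain small waves whose $H^s$ norm tends to infinity. We also show that the standing waves of the conformal flow are exactly the finite Blaschke products.
\end{abstract}

\section{Introduction}

The subject of this paper is the Hamiltonian system
\begin{equation}\label{CF}
in\,\dot f_n=\sum_{\substack{j,k,l\geq1\\ n+j=k+l}}\min(n,j,k,l)\,\overline{f_j}f_kf_l,\qquad n\geq1,
\end{equation}
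known as the \emph{conformal flow}. It was derived by Bizo\'n, Craps, Evnin, Hunik, Luyten and Maliborski \cite{Bizon}, with the unknowns $\alpha_n=f_{n+1}$, to describe small rotationally symmetric solutions of the conformally invariant wave equation
\begin{equation}\label{wave}
\partial_t^2\Phi+(1-\Delta)\Phi+\Phi^3=0,\qquad \Phi:\R\times\Sp\to\R.
\end{equation}
Without the factors $n$ and $\min(n,j,k,l)$, system \eqref{CF} would be the cubic Szeg\H{o} equation, whose generic smooth solutions have unbounded high Sobolev norms \cite{ann,livre}. The quadratic Szeg\H{o} equation has exponentially growing solutions \cite{Th1}, and in his classification of its traveling waves \cite{Th2}, Thirouin names \eqref{CF} among the equations for which these models should prepare the ground. However, no Lax pair is known for \eqref{CF}, and the explicit solutions of \cite{Bizon} only display bounded exchanges between modes. To our knowledge, it has remained open whether \eqref{CF} or \eqref{wave} can amplify a Sobolev norm by an arbitrarily large factor. We show that they can.

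Let us fix some notation. We identify $(f_n)$ with the function $f(z)=\sum_{n\geq1}f_nz^n$ on the unit disc $\mathbb D$. \emph{Holomorphic functions are considered modulo additive constants.} We set $\|f\|_s^2:=\sum n^{2s}|f_n|^2$, call $\D^s$ the corresponding Hilbert space, and write $\Pi_I$ for the projection onto the modes $n\in I$. Equation \eqref{CF} will be abbreviated as $i\dot f=\NN(f)$. It is globally well-posed in $\D^s$ for $s\geq\frac12$, it is invariant under $f\mapsto\varepsilon f(\varepsilon^2t)$, and it conserves the charge, the energy and the Hamiltonian,
\[
Q(f):=\|f\|_{1/2}^2,\qquad E(f):=\|f\|_1^2,\qquad \HH(f):=\sum_n n\,\NN_n(f)\overline{f_n}.
\]
The \emph{ground states}, which maximize $\HH$ for $Q=1$, are the automorphisms of the disc \cite{BHP1}. The one given by
\[
\varphi_N(z):=\frac{z+a_N}{1+a_Nz},\qquad a_N:=\frac{N-1}{N+1},\qquad N\in[1,\infty),
\]
lives at frequencies of order $N$, in the sense that $\|\varphi_N\|_s\simeq N^{s-1/2}$ for $s\geq0$.

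\begin{thm}[Almost complete energy cascade]\label{main}
Let $\varepsilon\in(0,1)$. There exist $c>0$, $0<\tau_1<\tau_2$ and constants $C_s$ with the following property. For every large $N$, there is a solution $f$ of \eqref{CF}, with a rational initial datum, such that
\[
\|f(0)-\varphi_N\|_s\leq\frac{C_s}{N}\,\|\varphi_N\|_s,\qquad\forall s\geq\tfrac12,
\]
and
\[
\sum_{n\geq cN^3}n^2|f_n(t)|^2\geq(1-\varepsilon)E(f),\qquad\forall t\in[\tau_1N^4,\tau_2N^4].
\]
In particular, at these times, $\|f(t)\|_s\gtrsim N^{2(s-1)}\|f(0)\|_s$ for every $s>1$.
\end{thm}

\begin{rem}
The relative size $1/N$ of the perturbation is optimal: see Remark \ref{sharp}.
\end{rem}

The mechanism behind Theorem \ref{main} also acts below the energy space, where it produces unbounded orbits.

\begin{thm}[Growth of Sobolev norms]\label{growth}
\leavevmode
\begin{enumerate}
\item Let $s>\frac12$, $s\neq1$, and $K>0$. There exist a smooth solution of \eqref{CF} and $T>0$ such that $\|f(0)\|_s\leq1/K$ and $\|f(T)\|_s\geq K$.
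\item Let $\frac12<s<1$. The data for which $\limsup_{t\to+\infty}\|f(t)\|_s=+\infty$ form a dense $G_\delta$ subset of $\D^s$.
\end{enumerate}
\end{thm}

Next we return to wave equations. We write $\vec\Phi=(\Phi,\partial_t\Phi)$ and $\mathbf H^s=H^s\times H^{s-1}$.

\begin{thm}[Weak turbulence on $\Sp$]\label{sphere}
Let $s>\frac12$, $s\neq1$, and $K>0$. There exist a smooth rotationally symmetric solution of \eqref{wave} and $T>0$ such that $\|\vec\Phi(0)\|_{\mathbf H^s}\leq1/K$ and $\|\vec\Phi(T)\|_{\mathbf H^s}\geq K$.
\end{thm}

With one more space variable, the cascade can be made to last forever.

\begin{thm}[Infinite cascade on $\R\times\Sp$]\label{guide}
Let $s\geq2$ and $\varepsilon>0$. The defocusing equation
\begin{equation}\label{wave4}
\partial_t^2\Phi-\partial_x^2\Phi+(1-\Delta_{\Sp})\Phi+\Phi^3=0,\qquad x\in\R,
\end{equation}
has a real solution $\vec\Phi\in C([0,\infty),\mathbf H^s(\R\times\Sp))$ such that $\|\vec\Phi(0)\|_{\mathbf H^s}\leq\varepsilon$ and, for some $c>0$,
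\[
\|\vec\Phi(t)\|_{\mathbf H^s}\geq(\log t)^c\qquad\text{for all large }t.
\]
\end{thm}

The existence of unbounded Sobolev orbits is a question raised by Bourgain \cite{Bo2}. Theorem \ref{sphere} is the counterpart for \eqref{wave} of the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} on the Schr\"odinger equation on $\mathbb T^2$, and Theorem \ref{guide} is the counterpart of that of Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} on $\R\times\mathbb T^d$. Among recent results, let us mention the infinite cascades of Chen \cite{Chen1,Chen2} for the half-wave and Schr\"odinger equations on tori, and the work of Kehle and Moschidis \cite{KM} on waves outside Schwarzschild--anti-de Sitter black holes. We do not obtain an unbounded orbit with $s>1$ for \eqref{CF} or for \eqref{wave}, and this question is left open.

The proof of Theorem \ref{main} rests on the fact that \eqref{CF} commutes with the automorphisms of the disc \cite{BBE,BHP2}. We perturb the ground state $z$ by a narrow packet of very high frequency, which has little charge but a large energy. The conservation laws, together with one adiabatic invariant, force the packet to remain coherent, so that the packet and the ground state revolve around each other like two bodies in the hyperbolic plane. After composition with $\varphi_N$, this revolution becomes an almost total exchange of energy. A two-body interaction is also the source of the growth found by G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} for the half-wave equation, but the mechanism and the proof are different here.

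\vspace{1em}
Our last result is a classification in the spirit of \cite{ann,Th2}. A \emph{standing wave} is a solution of the form $e^{-i\lambda t}f$ with $\lambda\in\R$.

\begin{thm}[Classification of standing waves]\label{standing}
A non-zero $f\in\D^{1/2}$ gives rise to a standing wave of \eqref{CF} if and only if $f=c\,\Theta$ modulo constants, where $c\in\mathbb C\setminus\{0\}$ and $\Theta$ is a non-constant finite Blaschke product. In that case $\lambda=|c|^2$.
\end{thm}

Blaschke products already appear among the stationary states of \cite{Bizon}. What is new is that there is no other standing wave. The proof uses the operator identity that underlies the Lax pair of the quadratic Szeg\H{o} equation \cite{Th2}.

\vspace{1em}
The plan is the following. Section \ref{prelim} contains the Hankel formulation of \eqref{CF} and its symmetries. Theorem \ref{main} is proved in Section \ref{proof}, Theorems \ref{growth}, \ref{sphere} and \ref{guide} in Section \ref{conseq}, and Theorem \ref{standing} in Section \ref{class}.

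\section{Notations and preliminaries}\label{prelim}

The facts in this section are known or elementary. We prove them in the form in which they will be used.

\subsection{Hankel operators}

To $f\in\D^{1/2}$ we associate the Hankel matrix $\Gamma_f:=(f_{p+q+1})_{p,q\geq0}$, whose Hilbert--Schmidt norm is $\|f\|_{1/2}$. Let $\NN(a,b,c)$ be the trilinear version of $\NN$, antilinear in $b$. If $n+j=k+l$, there are exactly $\min(n,j,k,l)$ matrices of size $2\times2$ with entries in $\mathbb N$, row sums $n-1,j-1$ and column sums $k-1,l-1$. Therefore
\begin{equation}\label{antidiag}
n\,\NN_n(a,b,c)=\sum_{p+q=n-1}\big(\Gamma_a\overline{\Gamma_b}\,\Gamma_c\big)_{pq}.
\end{equation}
We also use the Wiener norm $\|f\|_W:=\sum|f_n|$, and recall Carlson's inequality $\|f\|_W^2\lesssim\|f\|_0\|f\|_1$.

\begin{lemme}\label{tri}
The following bounds hold, with the arguments of $\NN$ in any order:
\begin{enumerate}
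\item $\|\NN(a,b,c)\|_{1/2}\leq\|a\|_{1/2}\|b\|_{1/2}\|c\|_{1/2}$;
\item $\|\NN(a,b,c)\|_s\leq\|a\|_W\|b\|_W\|c\|_s$ for $0\leq s\leq1$;
\item $\|\NN(a,b,c)\|_1\leq4\|a\|_1\|b\|_1\|c\|_0$.
\end{enumerate}
\end{lemme}

\begin{proof}
The first one is the Cauchy--Schwarz inequality in \eqref{antidiag}. The second one follows from $\min(n,l)\leq n^{1-s}l^s$ and Young's inequality. For the third one, use Young's inequality and Hardy's inequality $\sum_{j,k}x_jx_k/\max(j,k)\leq4\sum x_j^2$.
\end{proof}

Since $n\leq k+l$ in \eqref{CF}, we deduce from (i) and (iii) that
\[
\|\NN(f)\|_s\lesssim Q(f)\|f\|_s\quad(s\geq\tfrac12),\qquad\|\NN(f)\|_s\lesssim E(f)\|f\|_{s-1}\quad(s\geq1).
\]
The first bound and its trilinear version give a global continuous flow on $\D^s$. The second one gives, by induction on the integer $p\geq1$,
\begin{equation}\label{upper}
\|f(t)\|_p\leq C_p(1+E|t|)^{p-1}\|f(0)\|_p.
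\end{equation}

Let $L^2_+$ be the Hardy space, with scalar product $(\cdot|\cdot)$ linear on the left, and let $\Pi$ be the Szeg\H{o} projector. For $v=f/z$, the matrix of the antilinear Hankel operator $H_v:k\mapsto\Pi(v\bar k)$ is $\Gamma_f$. On each eigenspace of $H_v^2$, $H_v$ is a multiple of a conjugation. Hence $(\ker H_v)^\perp$ has an orthonormal basis $(e_j)$ with $H_ve_j=\rho_je_j$ and $\rho_j>0$. In terms of generating functions,
\begin{equation}\label{takagi}
\frac{f(z)-f(z')}{z-z'}=\sum_j\rho_je_j(z)e_j(z'),
\end{equation}
and \eqref{antidiag} yields
\begin{equation}\label{schmidt}
f'=\sum_j\rho_je_j^2,\qquad\NN(f)'=\sum_j\rho_j^3e_j^2,\qquad Q=\sum_j\rho_j^2,\qquad\HH=\sum_j\rho_j^4.
\end{equation}
In particular $0\leq\HH\leq Q^2$. Integral formulae for such Schatten norms go back to \cite{JUW}.

\subsection{The action of the M\"obius group}

Let $\psi$ be an automorphism of $\mathbb D$. We have $\psi(z)-\psi(z')=\sqrt{\psi'(z)}\sqrt{\psi'(z')}\,(z-z')$, and $k\mapsto\sqrt{\psi'}\,k\circ\psi$ is unitary on $L^2_+$. By \eqref{takagi}, replacing $f$ with $f\circ\psi$ leaves the $\rho_j$ unchanged and replaces $e_j$ with $\sqrt{\psi'}\,e_j\circ\psi$. Thus $Q$ and $\HH$ are invariant and $\NN(f\circ\psi)=\NN(f)\circ\psi$, so that \emph{$f\circ\psi$ is a solution whenever $f$ is}.

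The energy is not invariant. Set $a=\psi(0)$. On the circle we have $|\psi'\circ\psi^{-1}(z)|=|z-a|^2/(1-|a|^2)$, and a change of variables gives
\begin{equation}\label{boost}
E(f\circ\psi)=XE(f)-\re(YZ(f)),\qquad X:=\frac{1+|a|^2}{1-|a|^2},\quad Y:=\frac{2a}{1-|a|^2},
\end{equation}
where
\[
Z(f):=\sum_nn(n+1)\overline{f_n}f_{n+1},\qquad|Z|\leq E.
\]
It follows that $Z$ is conserved. The infimum of \eqref{boost} over $\psi$ is $(E^2-|Z|^2)^{1/2}$, so $E^2-|Z|^2$ is both conserved and M\"obius invariant. Note also that $|\psi_n|=(1-|a|^2)|a|^{n-1}$, whence
\begin{equation}\label{psi}
E(\psi)=X,\qquad\|\psi\|_s\simeq X^{s-1/2}\quad(s\geq0).
\end{equation}

Finally, if $\varphi_N(e^{i\theta})=e^{ix}$, then $\partial_\theta=\mu\partial_x$ with $\mu(x):=N\sin^2\frac x2+N^{-1}\cos^2\frac x2$. For an integer $p\geq1$, this gives
\begin{equation}\label{mu}
\|f\circ\varphi_N\|_p^2=\frac1{2\pi}\int_{-\pi}^\pi|(\mu\partial_x)^pf|^2\frac{dx}\mu,\qquad\|f\circ\varphi_N\|_0^2\leq\frac1{2\pi}\int_{-\pi}^\pi|f(e^{ix})-f(1)|^2\frac{dx}{\mu}.
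\end{equation}
By interpolation and Carlson's inequality, for $f$ in a bounded set of $C^\infty$ and all $N\geq1$,
\begin{equation}\label{scale}
\|f\circ\varphi_N\|_s\lesssim N^{s-1/2}\quad(s\geq0),\qquad\|f\circ\varphi_N\|_W\lesssim1.
\end{equation}

\section{Proof of the main theorem}\label{proof}

\subsection{A ground state and a wave packet}

We fix $\kappa>0$, $\tau_*>0$ and a real non-zero $\chi\in C_c^\infty((-1,1))$. In this section, constants may depend on them, but not on the small parameter $h>0$ nor on $N$. Define the polynomial $g^0$ by
\[
g^0_n:=c_h\,\chi\big(\sqrt h\,(n-1/h)\big),
\]
where $c_h\simeq h^{5/4}$ is chosen so that $\|g^0\|_0^2=\kappa h^2$. On the support of $g^0$ we have $|hn-1|\leq\sqrt h$. Moreover $\sum|g^0_{n+1}-g^0_n|^2\lesssim h^3$ and $\|g^0\|_W\lesssim h^{3/4}$. With Lemma \ref{tri} (ii), we get
\begin{equation}\label{init}
h^{-1}Q(g^0),\ E(g^0),\ Z(g^0)=\kappa+O(h^{1/2}),\qquad\HH(g^0)\lesssim h^{5/2}.
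\end{equation}
Let $w$ be the solution of \eqref{CF} with
\[
w(0)=r_0z+g^0,\qquad r_0:=(1-Q(g^0))^{1/2},
\]
so that $Q(w)=1$. The packet is concentrated near $z=1$, which makes it almost invisible after composition with $\varphi_N$.

\begin{lemme}\label{data}
For $N\geq h^{-1/2}$ and $s\geq\frac12$, we have $\|w(0)\circ\varphi_N-\varphi_N\|_s\leq C_s\sqrt h\,N^{s-1/2}$.
\end{lemme}

\begin{proof}
Set $\omega(x):=1+|x|/\sqrt h$ for $|x|\leq\pi$. Summation by parts gives $|\partial_x^jg^0|\lesssim h^{3/4-j}\omega^{-L}$ for all $j$ and $L$. Since $N^{-1}\leq Nh$, we also have $|\partial_x^j\mu|\lesssim Nh^{1-j}\omega^2$. Every term of $(\mu\partial_x)^pg^0$ contains an undifferentiated factor $\mu$, so \eqref{mu} gives
\[
\|g^0\circ\varphi_N\|_p^2\lesssim(Nh)^{2p-1}h^{3/2-2p}h^{1/2}=hN^{2p-1}.
\]
The same bound holds for $p=\frac12$ by invariance of $Q$. We conclude by interpolation, as $1-r_0=O(h)$.
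\end{proof}

\subsection{The packet remains coherent}

The next proposition is the heart of the paper.

\begin{prop}\label{coherent}
If $h$ is small enough, then for $0\leq t\leq\tau_*h^{-2}$ we can write
\[
w=e^{i\theta}\,u\circ\Psi,\qquad u=rz+g,\qquad g=\sum_{n\geq3}g_nz^n,
\]
where $r(t)>0$, $\theta(t)\in\R$, and $\Psi(t)$ is the automorphism of $\mathbb D$ defined by $\dot\Psi=b-\bar b\Psi^2$, $\Psi(0,z)=z$, for a smooth complex function $b(t)$. Furthermore,
\[
Q(g)\leq2\kappa h,\qquad E(u)\lesssim1,\qquad\bar b=ih^2Z(u)+O(h^{9/4}).
\]
\end{prop}

\begin{proof}
We use the notation $A:=\|g\|_0^2$, $m:=Q(g)=1-r^2$, $I:=E(g)$, and we measure the spread of the spectrum by
\begin{equation}\label{delta}
\delta:=h^{1/2}+h^{-2}\sum_n(1-hn)^2|g_n|^2=h^{1/2}+h^{-2}(A-2hm+h^2I).
\end{equation}
Our aim is to show that $\delta\lesssim h^{1/2}$.

\step{First}{Modulation.}
For any choice of $b$, the function $\tilde u:=w\circ\Psi^{-1}$ solves $\partial_t\tilde u=-i\NN(\tilde u)+L_b\tilde u$, where
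\[
(L_bv)_n:=\bar b(n-1)v_{n-1}-b(n+1)v_{n+1}.
\]
As long as $|\tilde u_1|>3|\tilde u_3|$, the relation $\bar b\tilde u_1-3b\tilde u_3=i\NN_2(\tilde u)$ determines $b$ as a smooth function of $(t,\Psi)$. We solve the resulting ODE for $\Psi$. Then $\tilde u_2$ stays equal to $0$, and we put $\theta:=\arg\tilde u_1$. We work on the largest subinterval of $[0,\tau_*h^{-2}]$ starting at $0$ on which this decomposition exists with
\begin{equation}\label{boot}
m<2\kappa h,\qquad\delta<1.
\end{equation}

With the convention $g_n=0$ for $n\leq2$, introduce
\[
S_n:=\sum_{k+l=n+1}g_kg_l,\qquad B_n:=\sum_l\overline{g_l}\,g_{l+n-1},\qquad J:=\sum_{k,l}\overline{g_{k+l-1}}\,g_kg_l.
\]
The minimum in \eqref{CF} equals $1$ as soon as one index does. Hence
\begin{equation}\label{expand}
\NN_1(u)=r^3+2rA+J,\qquad\NN_n(u)=\frac{2r^2}ng_n+\frac rn(S_n+2B_n)+\NN_n(g)\quad(n\geq2).
\end{equation}
The modes $n=1$ and $n=2$ give $\dot\theta=-r^2-\nu$ with $\nu:=2A+r^{-1}\re J$, and
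\begin{equation}\label{rb}
\dot r=\im J,\qquad\bar br-3bg_3=irB_2+i\NN_2(g).
\end{equation}
For $n\geq3$, setting $\omega_n:=1-2/n$ and $q_n:=-i\frac rn(S_n+2B_n)$, we find
\begin{equation}\label{gn}
\dot g_n=ir^2\omega_ng_n+i\nu g_n+q_n-i\NN_n(g)+(L_bg)_n.
\end{equation}

\step{Second}{Consequences of \eqref{boot}.}
From \eqref{delta}, $A\lesssim h^2$ and $I\lesssim1$. Apply the Cauchy--Schwarz inequality with the weight $\delta+(1-hn)^2$, whose inverse has a sum $O(h^{-1}\delta^{-1/2})$. This gives
\begin{equation}\label{wiener}
\|g\|_W^2\lesssim h\sqrt\delta.
\end{equation}
The low frequencies $g^-:=\Pi_{[1,1/(2h)]}g$ satisfy $\|g^-\|_0^2\leq4\delta h^2$. With $D:=z\partial_z$, we deduce
\begin{equation}\label{Dinv}
\|D^{-1}g\|_W\lesssim\|g^-\|_0+h\|g\|_W\lesssim h\sqrt\delta.
\end{equation}
Next, $|S_n|,|B_n|\leq A$ and $|J|+|\NN_2(g)|\lesssim\|g\|_WA\lesssim h^{5/2}$. So $|\nu|+|b|\lesssim h^2$, and $\bar b=iB_2+O(h^{5/2})$ by \eqref{rb}. Writing $1-h^2l(l+1)=(1-hl)+hl(1-h(l+1))$, we see that $|B_2-h^2Z(g)|\lesssim h^2\sqrt\delta$. As $Z(u)=Z(g)$,
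\begin{equation}\label{b}
\bar b=ih^2Z(u)+O(h^2\sqrt\delta).
\end{equation}

\step{Third}{The conservation laws control $\delta$ in terms of $r$.}
By \eqref{expand}, the conserved Hamiltonian is
\[
\HH(u)=r^4+4r^2A+4r\re J+\HH(g).
\]
The last term is nonnegative, and it is initially $O(h^{5/2})$. Therefore
\[
A\leq\kappa h^2+C\big(|r-r_0|+h^{5/2}\big).
\]
The quantity $E(u)^2-|Z(u)|^2=(r^2+I)^2-|Z(g)|^2$ is conserved too. It equals $1+2\kappa+O(h^{1/2})$ by \eqref{init}, and it is at least $r^4+2r^2I$ because $|Z(g)|\leq I$. Thus $I\leq\kappa+Ch^{1/2}$. Lastly $m=\kappa h+O(h^{3/2}+|r-r_0|)$. Inserting these three facts in \eqref{delta}, we obtain
\begin{equation}\label{lyap}
\delta\lesssim h^{1/2}+h^{-2}|r-r_0|.
\end{equation}

\step{Fourth}{The amplitude $r$ is an adiabatic invariant.}
We claim that
\begin{equation}\label{adiab}
|r(t)-r_0|\lesssim h^{5/2}+h^4\int_0^t\delta(t')\,dt'.
\end{equation}
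For $k,l\geq3$, the number $d_{kl}:=\omega_k+\omega_l-\omega_{k+l-1}$ increases with $k$ and with $l$, and $d_{33}=\frac1{15}$. Also $|d_{kl}-\omega_k|\leq2/l$. Hence the symmetric coefficients $\sigma_{kl}:=1/d_{kl}$ are bounded, and
\begin{equation}\label{sigma}
|\sigma_{kl}-\omega_k^{-1}|\lesssim\frac1l,\qquad|\sigma_{kl}-1|\lesssim\frac1k+\frac1l,\qquad|\sigma_{k+1,l}-\sigma_{kl}|\lesssim\frac1k.
\end{equation}
Set $\tilde J(g):=\sum_{k,l\geq3}\sigma_{kl}\,\overline{g_{k+l-1}}\,g_kg_l=O(h^{5/2})$, and let $d\tilde J[\,\cdot\,]$ be its differential at $g$, which only involves the modes $n\geq3$. By \eqref{gn},
\begin{equation}\label{dJ}
\frac d{dt}\tilde J=ir^2J+i\nu\tilde J+d\tilde J[L_bg]+d\tilde J[q]+R(g),\qquad R(g):=d\tilde J[-i\NN(g)].
\end{equation}
The real part of the first term is $-\frac d{dt}(r^3/3)$, and the second term is $O(h^{9/2})$. We examine the three others.

\emph{The modulation term.} After shifting indices,
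\begin{align*}
d\tilde J[L_bg]={}&\bar b\sum_{k,l\geq3}\big(k\sigma_{k+1,l}+l\sigma_{k,l+1}-(k+l)\sigma_{kl}\big)\overline{g_{k+l}}\,g_kg_l\\
&+b\sum_{k,l\geq3}\big((k+l-2)\sigma_{kl}-k\sigma_{k-1,l}-l\sigma_{k,l-1}\big)\overline{g_{k+l-2}}\,g_kg_l,
\end{align*}
with $\sigma_{2,l}=\sigma_{k,2}=0$. The coefficients are bounded by \eqref{sigma}, so this is $O(|b|\,\|g\|_WA)=O(h^{9/2})$.

\emph{The quartic term.} Define $\tilde S_n:=\sum_{k+l=n+1}\sigma_{kl}g_kg_l$ and $\tilde B_n:=\sum_l\sigma_{nl}\overline{g_l}\,g_{l+n-1}$. Then
\[
\re d\tilde J[q]=\sum_{n\geq3}\frac rn\im\Big((S_n+2B_n)\overline{(\tilde S_n+2\tilde B_n)}\Big).
\]
By \eqref{sigma}, $\tilde S_n+2\tilde B_n=S_n+2\omega_n^{-1}B_n+\eta_n$, where
\[
|\eta_n|\lesssim\sum_l\frac{|g_l|}l\big(|g_{n+1-l}|+|g_{n-1+l}|\big).
\]
The contributions of $|S_n|^2$ and $|B_n|^2$ are real, and $\omega_n^{-1}-1=O(1/n)$. Consequently
\[
|\re d\tilde J[q]|\lesssim\sum_n\frac{|S_n||B_n|}{n^2}+A\sum_n\frac{|\eta_n|}n.
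\]
For $n\leq1/(4h)$ we have $|S_n|\leq\|g^-\|_0^2$, so the first sum is $O(\delta h^4+h^5)$. In the same range of $n$, we separate $l\leq1/(4h)$ from $l>1/(4h)$ in $\eta_n$, and find that $(\eta_n)$ has an $\ell^2$ norm bounded by a constant times $\|g^-\|_0^2+h\|g\|_W\|g\|_0\lesssim\delta h^2+h^{5/2}$. For $n>1/(4h)$, we use that $\|\eta\|_{\ell^2}\lesssim\|D^{-1}g\|_W\|g\|_0\lesssim h^2$ and that $(1/n)$ has an $\ell^2$ norm $O(h^{1/2})$. Since $\delta\geq h^{1/2}$, we arrive at
\[
|\re d\tilde J[q]|\lesssim\delta h^4.
\]

\emph{The quintic term.} The function $R(g)$ is a sum of monomials of degree $5$, with bounded coefficients, whose indices are tied by one linear relation with coefficients $\pm1$. The associated $5$-linear form is therefore bounded by the $\|\cdot\|_0$ norms of any two arguments times the Wiener norms of the three others. In particular $R=O(h^{7/2})$. Besides, $R(e^{i\alpha}g)=e^{i\alpha}R(g)$. Now \eqref{gn} can be written
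\[
\dot g=ig-2ir^2D^{-1}g+\varrho,\qquad\|\varrho\|_0\lesssim(m+|\nu|)\|g\|_0+A+\|g\|_W^2\|g\|_0+|b|\,\|g\|_1\lesssim h^2.
\]
Thanks to \eqref{wiener} and \eqref{Dinv},
\[
\Big|\frac{dR}{dt}-iR\Big|\lesssim\|D^{-1}g\|_W\|g\|_W^2A+\|g\|_W^3\|g\|_0\|\varrho\|_0\lesssim\delta h^4.
\]

Taking the real part of \eqref{dJ}, we have proved that
\[
\frac d{dt}\Big(\frac{r^3}3+\re\tilde J-\im R\Big)=O(\delta h^4),
\]
which implies \eqref{adiab}.

\vspace*{1ex}
We can now conclude. By \eqref{lyap}, \eqref{adiab} and Gronwall's lemma, $\delta\lesssim h^{1/2}$ and $|r-r_0|\lesssim h^{5/2}$, since $t\leq\tau_*h^{-2}$. For small $h$ this improves on \eqref{boot}. As $b$ is bounded and $r>4|g_3|$, the decomposition extends to the whole interval $[0,\tau_*h^{-2}]$. The formula for $b$ is \eqref{b}.
\end{proof}

\subsection{The exchange of energy}

We now observe the motion from the frame of $\varphi_N$. Set
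\[
p(\tau):=\frac{2\kappa}{1+2\kappa}\sin^2\big(\sqrt{1+2\kappa}\;\tau\big).
\]

\begin{prop}\label{exchange}
Let $h$ be small, $N\geq h^{-1/2}$ and $f:=w\circ\varphi_N$. Then $E(f)=\frac N2(1+O(h^{1/2}))$. For $\tau:=h^2t\in[0,\tau_*]$, we have $f=re^{i\theta}\psi+G$, where $\psi(t)$ is an automorphism of $\mathbb D$, $r=1+O(h)$, and
\[
E(\psi)=\frac N2\big(1-p(\tau)+O(h^{1/4})\big),\qquad E(G)=\frac N2\big(p(\tau)+O(h^{1/4})\big),\qquad Q(G)\leq2\kappa h.
\]
\end{prop}

\begin{proof}
Take $\psi:=\Psi\circ\varphi_N$ and $G:=e^{i\theta}g\circ\psi$, and let $X$, $Y$ be associated with $\psi$ by \eqref{boost}. Initially $X=\frac12(N+N^{-1})$ and $Y=\frac12(N-N^{-1})$, so the value of $E(f)$ follows from \eqref{boost} and \eqref{init}.

The point $a=\psi(t,0)$ obeys $\dot a=b-\bar ba^2$. On the other hand, $E(u)$ and $Z(u)$ vary only through the term $L_bu$ of the equation of $u$. Direct computations give
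\[
\dot X=2\re(\bar bY),\qquad\dot Y=2bX,\qquad\frac d{dt}E(u)=2\re(bZ(u)),\qquad\frac d{dt}Z(u)=2\bar bE(u).
\]
By Proposition \ref{coherent}, the derivatives of $E(u)$ and $|Z(u)|^2$ are $O(h^{9/4})$. Hence $E(u)=1+\kappa+O(h^{1/4})$ and $|Z(u)|^2=\kappa^2+O(h^{1/4})$. Moreover $|Y|\leq X\lesssim N$ by Gronwall's lemma. Setting $\zeta:=YZ(u)$, we obtain, up to errors $O(Nh^{1/4})$,
\[
\frac{dX}{d\tau}=-2\im\zeta,\qquad\frac{d\zeta}{d\tau}=-2i\kappa^2X+2i(1+\kappa)\zeta,\qquad\re\zeta=(1+\kappa)X-\frac N2.
\]
The last relation is \eqref{boost}, applied to $u$. Thus, with the same errors,
\[
\frac d{d\tau}\im\zeta=2(1+2\kappa)X-(1+\kappa)N,\qquad X(0)=\frac N2,\qquad\im\zeta(0)=0.
\]
Solving this harmonic oscillator gives $X=\frac N2(1-p(\tau)+O(h^{1/4}))$. It remains to note that $E(\psi)=X$, and that $E(G)=XI-\re\zeta=E(f)-r^2X$ by \eqref{boost}.
\end{proof}

The function $G$ has a large energy and a small charge, so it must live at high frequencies. More precisely, for $c>0$, we have $E(\Pi_{[1,cN/h)}G)\leq2\kappa cN$. By \eqref{psi}, $\|\Pi_{[cN/h,\infty)}\psi\|_1\leq\frac h{cN}\|\psi\|_2\lesssim c^{-1}h\sqrt N$. Hence
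\begin{equation}\label{tail}
E\big(\Pi_{[cN/h,\infty)}f(t)\big)\geq\big(p(\tau)-4\kappa c-o(1)\big)E(f)\qquad\text{as }h\to0,
\end{equation}
uniformly in $\tau\in[0,\tau_*]$ and $N\geq h^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\kappa$ so large that $p>1-\varepsilon/3$ on an interval $[\tau_1,\tau_2]$. Take $\tau_*=\tau_2$, $c=\varepsilon/(12\kappa)$ and $h=N^{-2}$. The statement is then given by Lemma \ref{data} and \eqref{tail}.
\end{proof}

\begin{rem}\label{sharp}
Suppose that $\|f(0)-\varphi_N\|_1=o(N^{-1})\|\varphi_N\|_1$ as $N\to\infty$. By \eqref{boost}, composition with $\varphi_N^{\pm1}$ has norm at most $\sqrt N$ on $\D^1$. So $v:=f\circ\varphi_N^{-1}$ satisfies $\|v(0)-z\|_1=o(1)$. The conservation of $Q$ and of $E-Q=\sum n(n-1)|v_n|^2$ keeps $v(t)$ within $o(1)$ of the circle $\{e^{i\theta}z\}$ in $\D^1$. Hence $\inf_\theta\|f(t)-e^{i\theta}\varphi_N\|_1=o(\|\varphi_N\|_1)$ uniformly in time, and no cascade takes place.
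\end{rem}

\section{Growth of Sobolev norms}\label{conseq}

\subsection{The conformal flow}

In Proposition \ref{exchange} we may keep $h$ fixed and let $N$ go to infinity. This gives an amplification which works at every large frequency.

\begin{lemme}\label{ampli}
Let $s>\frac12$, $s\neq1$, and $K>0$. There exist a smooth solution $w$ of \eqref{CF}, $T>0$ and $R>1$ such that, for all large $N$,
\[
\|w(0)\circ\varphi_N\|_s\leq N^{s-1/2},\qquad\|\Pi_{[N/R,RN]}(w(T)\circ\varphi_N)\|_s\geq KN^{s-1/2}.
\]
\end{lemme}

\begin{proof}
We use the solution of Section \ref{proof}, with $T_1:=\pi h^{-2}/(2\sqrt{1+2\kappa})$ and $\tau_*=\pi$. By the scaling invariance, it suffices to make the ratio of the two norms large.

If $s>1$, take $\kappa=1$ and $T=T_1$, so that $p=\frac23$. By \eqref{tail} with $c=\frac1{24}$, the modes $n\geq N/(24h)$ of $f(T)$ carry an energy at least $N/5$ when $h$ is small. By \eqref{scale} with $s=2$, the modes $n>RN$ carry less than $N/10$ if $R=R(h)$ is large. The second norm is thus at least a constant times $h^{1-s}N^{s-1/2}$. The first one is $O(N^{s-1/2})$ uniformly in $h$, by Lemma \ref{data}. It remains to choose $h$ small.

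If $s<1$, we start at time $T_1$ and stop at time $2T_1$. We have $\|G\|_s\leq Q(G)^{1-s}E(G)^{s-1/2}$. So Proposition \ref{exchange} and \eqref{psi} give, as $h\to0$,
\[
\|f(T_1)\|_s\leq C_s\big(\kappa^{1/2-s}+o(1)\big)N^{s-1/2},
\]
with $C_s$ independent of $\kappa$. At time $2T_1$ we have $E(\psi)=\frac N2(1+o(1))$ and $Q(G)=o(1)$. The explicit coefficients of $\psi$ then show that $\|\Pi_{[N,2N]}f(2T_1)\|_{1/2}$ is larger than an absolute constant. We choose $\kappa$ large, then $h$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Let $\eta>0$, take $w,T,R$ from Lemma \ref{ampli}, and set
\begin{equation}\label{W}
\varepsilon:=\eta N^{1/2-s},\qquad V(t):=\varepsilon\,w(\varepsilon^2t)\circ\varphi_N.
\end{equation}
This is a solution with $\|V(0)\|_s\leq\eta$ and $\|\Pi_{[N/R,RN]}V(T/\varepsilon^2)\|_s\geq\eta K$. Since $\eta$ and $K$ are arbitrary, (i) follows.

For (ii), we combine a Baire argument as in \cite{livre,Hani} with Bourgain's high--low decomposition \cite{Bo1}. Let $v^0$ be a polynomial, and let $V+v$ be the solution starting from $V(0)+v^0$. The term $\NN(v)$ does not contribute to the derivative of $E(v)$. So Lemma \ref{tri} and \eqref{scale} give, for $t\leq T/\varepsilon^2$,
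\[
\frac d{dt}\|v\|_1\leq3\|V\|_W^2\|v\|_1+12\|V\|_0\|v\|_1^2\leq C\varepsilon^2\Big(\|v\|_1+\eta^{-1}N^{s-1}\|v\|_1^2\Big),
\]
where $C$ does not depend on $N$. As $s<1$, $\|v\|_1$ remains bounded on this interval, uniformly for large $N$. Therefore $\|\Pi_{[N/R,RN]}v\|_s\to0$, and $\|(V+v)(T/\varepsilon^2)\|_s\geq\eta K/2$ for large $N$. We have shown that for each integer $M$, the open set of data such that $\sup_{t\geq0}\|f(t)\|_s>M$ is dense in $\D^s$. Baire's theorem ends the proof.
\end{proof}

\subsection{The wave equation on the sphere}

We normalize the measure of $\Sp$. With $\vartheta$ the polar angle, the zonal harmonics $\xi_n:=\sin n\vartheta/\sin\vartheta$ are orthonormal and satisfy
\[
(1-\Delta)\xi_n=n^2\xi_n,\qquad\xi_k\xi_l=\sum_{0\leq i<\min(k,l)}\xi_{k+l-1-2i}.
\]
Hence $\int\xi_n\xi_j\xi_k\xi_l$ equals $\min(n,j,k,l)$ if $n+j=k+l$, and vanishes if one index is the sum of the three others. It follows that the free wave $U_f(t):=2\re\sum f_ne^{-int}\xi_n$ satisfies
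\begin{equation}\label{reson}
\frac1{2\pi}\int_0^{2\pi}e^{int}\big(U_f(t)^3\,\big|\,\xi_n\big)\,dt=3n\,\NN_n(f),\qquad\frac1{2\pi}\int_0^{2\pi}\!\!\int_{\Sp}U_f^4=6\HH(f).
\end{equation}
We use the norms for which $\|\vec U_f(t)\|_{\mathbf H^s}=2\|f\|_s$.

\begin{proof}[Proof of Theorem \ref{sphere}]
Smooth solutions of \eqref{wave} are global. A zonal one can be written $\vec\Phi(t)=\vec U_{f(t)}(t)$, where
\begin{equation}\label{profile}
2in\dot f_n=e^{int}\big(\Phi^3\,\big|\,\xi_n\big).
\end{equation}
Since $\HH\leq Q^2$, \eqref{reson} contains the Strichartz estimate $\|U_f\|_{L^4([0,2\pi]\times\Sp)}\lesssim\|f\|_{1/2}$. By duality and the Christ--Kiselev lemma \cite{CK}, the Duhamel operator on $[0,2\pi]$ maps zonal sources in $L^{4/3}$ to $L^4\cap C_t\mathbf H^{1/2}$. If $\|f(0)\|_{1/2}$ is small, a continuity argument then gives $\|\Phi-U_{f(0)}\|_{L^4}\lesssim\|f(0)\|_{1/2}^3$. Inserting this in \eqref{profile} and using \eqref{reson}, we get
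\begin{equation}\label{euler}
\big\|f(2\pi)-f(0)+3\pi i\,\NN(f(0))\big\|_{1/2}\lesssim\|f(0)\|_{1/2}^5.
\end{equation}

Now take $f(0)=V(0)$, with the notation \eqref{W}. By \eqref{euler}, the sequence $\varepsilon^{-1}f(2\pi k)$ follows Euler's scheme for \eqref{CF}, with step $3\pi\varepsilon^2$ and with errors $O(\varepsilon^4)$ per step in $\D^{1/2}$. The field $\NN$ is Lipschitz on the balls of $\D^{1/2}$, and $Q(w\circ\varphi_N)$ does not depend on $N$. For $k=\lfloor T/(3\pi\varepsilon^2)\rfloor$, the discrete Gronwall lemma therefore gives
\[
\|f(2\pi k)-\varepsilon\,w(T)\circ\varphi_N\|_{1/2}\leq C\varepsilon^3,
\]
with $C$ independent of $N$. Consequently $\|f(2\pi k)\|_s\geq\eta(K-CR^{s-1/2}\varepsilon^2)$, while $\|f(0)\|_s\leq\eta$. Since $\varepsilon\to0$ as $N\to\infty$, and $\eta$ and $K$ are arbitrary, the theorem is proved.
\end{proof}

\subsection{An infinite cascade}

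As in \cite{HPTV,HT}, the unconfined direction carries a family of independent copies of the resonant system. We assign the solutions of Theorem \ref{main} to disjoint sets of velocities, and we solve \eqref{wave4} backwards from infinity. The use of hyperbolic coordinates for this purpose is classical for the Klein--Gordon equation on the line, see \cite{LS}.

\begin{proof}[Proof of Theorem \ref{guide}]
Let $q:=\max(3,\lceil s\rceil)$, so that $3s-3\geq q$. Let $\eta\in(0,1)$ be small. Constants are independent of $\eta$.

\step{First}{The profile.}
Let $f^N$ be the solution of Theorem \ref{main} for the parameter $\frac12$, and put $w^N(\sigma):=\eta N^{-q}f^N(\frac32\eta^2N^{-2q}\sigma)$. Then $i\partial_\sigma w^N=\frac32\NN(w^N)$ and $\|w^N(0)\|_q\lesssim\eta N^{-1/2}$. Moreover
\[
\|w^N(\sigma)\|_s\gtrsim\eta N^{3s-5/2-q}\geq\eta N^{1/2}\qquad\text{for }\sigma\in I_N:=\tfrac23\eta^{-2}N^{2q+4}\,[\tau_1,\tau_2].
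\]
Take $N_k:=\beta^k$ for $k\geq k_0$, with $\beta>1$ so close to $1$ that $[\sigma-1,\sigma]$ lies in some $I_{N_k}$ for every large $\sigma$. Choose $\chi_k\in C_c^\infty((0,1))$ with values in $[0,1]$ and disjoint supports, equal to $1$ on an interval of length $\gtrsim k^{-2}$, and such that $|\chi_k^{(j)}|\leq C_jk^{2j}$. The function
\[
F(\sigma,y):=\sum_k\chi_k(y)\,w^{N_k}\big(\chi_k(y)^2\sigma\big)
\]
solves $i\partial_\sigma F=\frac32\NN(F)$ for each $y$. By \eqref{upper} and the equation, it is smooth with values in $\D^q$, and for $\sigma\geq0$,
\begin{equation}\label{F}
\|F\|_1\lesssim\eta,\qquad\|\partial_\sigma^i\partial_y^jF\|_q\leq C_{ij}\,\eta\,(1+\sigma)^{C_{ij}}.
\end{equation}

\step{Second}{An approximate solution.}
Set $t=\rho\cosh y$, $x=\rho\sinh y$ and $\Phi=\rho^{-1/2}v$. The left-hand side of \eqref{wave4} becomes
\[
\rho^{-1/2}\Big(\partial_\rho^2v+(1-\Delta_{\Sp})v+\rho^{-1}v^3+\rho^{-2}\big(\tfrac14v-\partial_y^2v\big)\Big).
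\]
Let $v_0(\theta,\sigma,y):=U_{F(\sigma,y)}(\theta)$, and let $v_1(\theta,\sigma,y)$ solve
\[
(\partial_\theta^2+1-\Delta_{\Sp})v_1=-v_0^3-2\partial_\theta\partial_\sigma v_0,\qquad v_1=\partial_\theta v_1=0\ \text{ at }\theta=0.
\]
By \eqref{reson} and the equation of $F$, the right-hand side has no component along $e^{\pm in\theta}\xi_n$. Hence $v_1$ is $2\pi$-periodic in $\theta$. By \eqref{F}, the embedding $H^1(\Sp)\subset L^6$ and the energy estimate, for $0\leq k\leq q$, the functions $\partial_\theta^kv_0$, $\partial_\theta^kv_1$ and each of their derivatives in $(\sigma,y)$ are $O(\eta(1+\sigma)^C)$ in $H^{q-k}(\Sp)$.

For $t\geq t_0:=e^2$, define $\Phi_a:=\rho^{-1/2}(v_0+\rho^{-1}v_1)(\rho,\log\rho,y)$. It is supported in $\{0\leq y\leq1\}$, where $\rho\simeq t$ and $0\leq x\leq t$. Let $\mathcal R$ be the left-hand side of \eqref{wave4} evaluated at $\Phi_a$. The terms of order $\rho^{-1/2}$ and $\rho^{-3/2}$ cancel by construction. The remaining ones are either cubic in $(v_0,v_1)$, or linear with at most one derivative in $\theta$. Writing $L$ for a large enough power of $\log t$, we get
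\begin{gather*}
\|\mathcal R(t)\|_{H^{q-1}(\R\times\Sp)}\lesssim\eta t^{-2}L,\qquad\|\Phi_a(t)\|_{L^\infty_xL^6(\Sp)}\lesssim\eta t^{-1/2},\\
\|\nabla^j\Phi_a(t)\|_{L^\infty_xL^6(\Sp)}\lesssim\eta t^{-1/2}L\qquad(j\leq q-1).
\end{gather*}

\step{Third}{The exact solution.}
With $\Omega:=(1-\partial_x^2-\Delta_{\Sp})^{1/2}$, the function $\Phi=\Phi_a+\Xi$ solves \eqref{wave4} if
\begin{equation}\label{fixed}
\Xi(t)=\int_t^\infty\frac{\sin((t-t')\Omega)}\Omega\big(\mathcal R+3\Phi_a^2\Xi+3\Phi_a\Xi^2+\Xi^3\big)(t')\,dt'.
\end{equation}
Fix $\frac34=\gamma_1>\dots>\gamma_q=\frac23$, and set $\|\Xi\|_*:=\max_{1\leq j\leq q}\sup_{t\geq t_0}t^{\gamma_j}\|\Xi(t)\|_{H^j}$. We apply Leibniz's rule and H\"older's inequality, with $H^1(\R\times\Sp)\subset L^2_xL^6(\Sp)$. A factor $L$ only occurs when a derivative falls on $\Phi_a$, so that
\[
\|\Phi_a^2\Xi\|_{H^{j-1}}\lesssim\eta^2t^{-1}\big(\|\Xi\|_{H^j}+L^2\|\Xi\|_{H^{j-1}}\big)\lesssim\eta^2t^{-1-\gamma_j}\|\Xi\|_*,
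\]
the term with $L^2$ being absent for $j=1$. Since $H^q(\R\times\Sp)$ is an algebra,
\[
\|\Phi_a\Xi^2\|_{H^{q-1}}+\|\Xi^3\|_{H^{q-1}}\lesssim t^{-11/6}L\,\|\Xi\|_*^2+t^{-2}\|\Xi\|_*^3\lesssim t^{-7/4}\big(\|\Xi\|_*^2+\|\Xi\|_*^3\big).
\]
The analogous bounds hold for differences. For small $\eta$, \eqref{fixed} is thus a contraction on a ball $\{\|\Xi\|_*\leq C\eta\}$. Its solution satisfies $\|\vec\Xi(t)\|_{\mathbf H^q}\lesssim\eta t^{-2/3}$, and $\|\vec\Phi(t_0)\|_{\mathbf H^q}\lesssim\eta$.

Finally, $\partial_t\rho=\cosh y$ and $dx=t\,dy/\cosh^2y$. Counting only the derivatives along $\Sp$, we find, as $t\to\infty$,
\[
\|\vec\Phi(t)\|_{\mathbf H^s}^2\gtrsim\int_0^1\|F(\log t-\log\cosh y,\,y)\|_s^2\,dy-o(1)\gtrsim\eta^2k^{-2}N_k-o(1),
\]
where $k$ is such that $[\log t-1,\log t]\subset I_{N_k}$. Since $N_k\simeq(\eta^2\log t)^{1/(2q+4)}$, the theorem follows after a translation in time.
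\end{proof}

\section{Classification of standing waves}\label{class}

\begin{proof}[Proof of Theorem \ref{standing}]
Suppose that $\NN(f)=\lambda f$ with $f\neq0$, so that $\lambda=\HH/Q>0$. Let $v=f/z$, and let $\rho_j$, $e_j$ be as in \eqref{takagi}. Setting $c_j:=\rho_j(\rho_j^2-\lambda)$, the equation reads $\sum c_je_j^2=0$ by \eqref{schmidt}.

We use the following remark. If $(c_j)\in\ell^2$ is real and $\sum c_je_j^2=0$ on $\mathbb D$, then the Hilbert--Schmidt matrix with generating function $\sum c_je_j(z)e_j(z')$ has a zero sum along each antidiagonal. It is therefore orthogonal to all Hilbert--Schmidt Hankel matrices, that is,
\begin{equation}\label{orth}
\sum_jc_j\,(H_\phi e_j|e_j)=0,\qquad\forall\phi\in H^{1/2}\cap L^2_+.
\end{equation}

\step{First}{A second relation between the $e_j^2$.}
The function $\lambda f'=\sum\rho_j^3e_j^2$ belongs to the Hardy class of exponent $1$, so $\|f\|_W<\infty$ by Hardy's inequality. Thus $v\in H^{1/2}\cap L^\infty$, and the symbols $v^2$ and $\Pi(|v|^2)$ are admissible in \eqref{orth}. Let $T_v:k\mapsto\Pi(vk)$ be the Toeplitz operator. The identities behind the Lax pair of \cite[Theorem 2]{Th2} are
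\[
H_{\Pi(|v|^2)}=T_{\bar v}H_v,\qquad H_{v^2}=T_vH_v+H_vT_{\bar v}-(v|\cdot)v.
\]
They follow from $v\bar k=\Pi(v\bar k)+\overline{\Pi(\bar vk)}-(v|k)$, and they hold for every bounded $v\in L^2_+$. Put $t_j:=(T_ve_j|e_j)$. Since $(H_vk|k')=(H_vk'|k)$, we have $(v|e_j)=\rho_je_j(0)$, and
\[
(H_{\Pi(|v|^2)}e_j|e_j)=\rho_j\overline{t_j},\qquad(H_{v^2}e_j|e_j)=2\rho_jt_j-\rho_j^2e_j(0)^2.
\]
Two applications of \eqref{orth} give $\sum c_j\rho_j^2e_j(0)^2=0$. For every automorphism $\psi$, the function $f\circ\psi$ is again a standing wave with the same $\lambda$ and $\rho_j$, and the point $0$ is replaced by $\psi(0)$. Hence
\[
\sum_jc_j\rho_j^2e_j^2=0\quad\text{on }\mathbb D.
\]

\step{Second}{$H_v$ is a multiple of a partial isometry.}
We apply \eqref{orth} with $\phi=v$ to the sequences $(c_j)$ and $(c_j\rho_j^2)$. This gives $\sum c_j\rho_j=\sum c_j\rho_j^3=0$, whence
\[
\sum_j\rho_j^2(\rho_j^2-\lambda)^2=0.
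\]
All the $\rho_j$ are thus equal to $\sqrt\lambda$, and there are finitely many of them.

\step{Third}{Determination of $f$.}
The description of such Hankel operators is classical \cite{Peller}, and we recall the argument. The kernel of $H_v$ is shift invariant and has finite codimension. By Beurling's theorem it equals $\Theta L^2_+$, with $\Theta$ a finite Blaschke product. The range of $H_v$ is $\mathcal K:=(\Theta L^2_+)^\perp$, on which $k\mapsto\bar z\Theta\bar k$ is an isometric involution. By Nehari's theorem, $v=\Pi(\phi)$ with $\|\phi\|_{L^\infty}=\sqrt\lambda$. For $k\in\mathcal K$ we have $\|\Pi(\phi\bar k)\|=\sqrt\lambda\|k\|\geq\|\phi\bar k\|$, so $\phi\bar k=H_vk\in\mathcal K$. Composing with the involution, we see that multiplication by $\phi z\bar\Theta$ preserves the finite-dimensional space $\mathcal K$. It has an eigenvector, which is non-zero almost everywhere. So $\phi z\bar\Theta$ is a constant $c$, and $f=c(\Theta-\Theta(0))$.

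Conversely, for such an $f$, the operator $H_v$ vanishes on $\Theta L^2_+$ and equals $c$ times the above involution on $\mathcal K$. Then $\rho_j=|c|$ for all $j$, and $\NN(f)=|c|^2f$ by \eqref{schmidt}.
\end{proof}

\end{document}
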